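\documentclass[10pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Two or infinitely many periodic billiard orbits]{Two or infinitely many periodic orbits in non-convex billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a planar billiard table with smooth boundary has either exactly two or infinitely many periodic trajectories, provided that the curvature of the boundary nowhere vanishes to infinite order. No convexity or non-degeneracy is assumed, and all real-analytic tables are covered. In this generality, only the existence of one periodic trajectory was known. The proof uses a disk-like surface of section for the non-smooth billiard flow and the winding of the wave front emitted by the boundary.
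\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection*{Historical overview}
A \emph{table} is a compact connected domain $\Omega\subset\R^2$ with $C^\infty$ boundary. A \emph{periodic trajectory} is a closed polygon in $\Omega$ whose vertices lie on $\partial\Omega$ and obey the law of reflection. As usual, its edges are allowed to touch the boundary, and we identify trajectories that differ by iteration, time shift or reversal. A periodic trajectory that hits the boundary at a right angle is a \emph{brake trajectory}. It runs back and forth along a polygonal arc, and it is called a \emph{double normal} if this arc is a single segment.

Birkhoff \cite{Bi} showed that a strictly convex table has infinitely many periodic trajectories. Without convexity, both classical proofs break down: the billiard map is discontinuous, and a longest inscribed polygon may leave the table. A non-convex table need not even have a double normal, see \cite{Ta}. Benci and Giannoni \cite{BG} proved that every table has one periodic trajectory, and their method was refined by Albers--Mazzucchelli \cite{AM} and Irie \cite{Ir}. To our knowledge, it has remained open whether there is always a second one.

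The strongest multiplicity result so far is due to Witt \cite{Wi}. He considers simply connected tables with two intersecting double normals that have no tangencies and satisfy a non-resonance condition. For these he obtains infinitely many periodic trajectories, with quadratic growth.

Much more is known for smooth flows. A Riemannian two-sphere has infinitely many closed geodesics by Bangert \cite{Ba} and Franks \cite{Fr}. A Reeb flow on the three-sphere has two or infinitely many closed orbits, by work that extends from Hofer--Wysocki--Zehnder \cite{HWZ1,HWZ2} to Cristofaro-Gardiner--Hryniewicz--Hutchings--Liu \cite{CHHL}. These theorems do not apply to billiards, whose flow is not differentiable. Nor do they pass to the limit from soft walls, since the closed orbits they provide may merge or become arbitrarily long.

\subsection*{Main result}
A table is of \emph{finite type} if every zero of the curvature of $\partial\Omega$ has finite order. This is the standard condition under which the billiard flow is uniquely defined at all times \cite{MS}. It holds for all real-analytic tables and for an open and dense set of smooth ones.

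\begin{thm}\label{mainint}
A table of finite type has either exactly two or infinitely many periodic trajectories. More precisely, if it has only finitely many brake trajectories, then it is simply connected and has exactly two periodic trajectories, both of which are brake trajectories.
\end{thm}

We call a table of finite type with exactly two periodic trajectories \emph{exceptional}. Such a table has to resemble a harmonic oscillator with incommensurable frequencies.

\begin{thm}\label{rigid}
On an exceptional table, one of the two brake arcs consists of at most two segments. Let $\gamma$ be such an arc and let $\gamma'$ be the other one. Then $\gamma$ and $\gamma'$ meet in exactly one point. If $\gamma'$ is nowhere tangent to the boundary, then it is elliptic, and its rotation number is irrational and equal to the ratio of lengths $|\gamma'|/|\gamma|$.
\end{thm}

\begin{cor}\label{classes}
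A table $\Omega$ of finite type has infinitely many brake trajectories in each of the following cases.
\begin{enumerate}
\item $\Omega$ is not simply connected.
\item $\Omega$ has a double normal without tangencies that locally minimizes the length of chords.
\item $\Omega$ has two double normals without tangencies.
\item $\partial\Omega$ consists of components of a non-singular algebraic curve with algebraic coefficients, and no periodic trajectory is tangent to it.
\end{enumerate}
\end{cor}

For tables of finite type, case (3) removes the intersection and non-resonance hypotheses from the existence statement in \cite{Wi}. We do not obtain the growth rate of that paper. We also do not know whether exceptional tables exist. Thus the two-or-infinity alternative is settled for all tables of finite type, but Birkhoff's conclusion is not.

\subsection*{Method}
The plan follows Bangert's treatment of closed geodesics \cite{Ba}, see also \cite{CKMS}: either the unit vectors over a simple closed orbit form a global surface of section, or there is a locally shortest closed orbit. For billiards the role of the latter is played by a \emph{neck}, a double normal from which the walls diverge on at least one side.

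We cut the table along necks for as long as possible. In the remaining piece, a theorem of Irie yields an embedded brake arc $\gamma$. The unit vectors that cross $\gamma$ in a given direction form a disk, as for the divides of A'Campo \cite{AC}. A barrier argument shows that every orbit crosses $\gamma$ again, unless it runs into a neck.

We then follow the wave front that consists of all rays leaving the boundary perpendicularly. Its self-intersections in phase space are brake orbits. If there is a neck, the front draws a spiral on the disk, and the time-reversed front draws a spiral of the opposite handedness. By recurrence, an iterate of the first spiral winds around the same point as the second, so they intersect infinitely often. This is related to the area argument for hyperbolic binding orbits in \cite{HWZ2}, but it needs neither hyperbolicity nor transversality.

If there is no neck, the return map is a reversible area-preserving homeomorphism of the open disk. Kang \cite{Ka} proved that such maps have one or infinitely many symmetric periodic points. We use the classical method of symmetry lines directly, because it also produces the semiconjugacy to a rotation on which Theorem \ref{rigid} rests.

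\subsection*{Outlook}
A particle in an anisotropic quadratic potential well can have exactly two periodic orbits. Any proof of the following statement must therefore distinguish hard walls from soft ones.

\begin{con}
There are no exceptional tables.
\end{con}

It would also be interesting to remove the finite type condition, and to find a lower bound for the number of trajectories in terms of their length. Corollary \ref{growth} gives quadratic growth in terms of a crossing number for tables without necks.

\subsection*{Organization of the paper}
Section 2 collects facts about the billiard flow and about spirals in the plane. Necks are studied in Section 3, and the surface of section is constructed in Section 4. Section 5 contains the analysis of the wave front, and Section 6 describes the exceptional case. The results above are deduced in Section 7.

\section{Preliminaries}

\subsection{The billiard flow}
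Throughout, $\Omega$ is a table of finite type. The phase space $M$ is obtained from $\Omega\times S^1$ by identifying each unit vector at a boundary point with its mirror image. Its points are called \emph{states}.

\begin{thm}[Melrose--Sj\"ostrand \cite{MS}, see also {\cite[Section 24.3]{Ho}}]\label{flow}
The billiard motion extends to a continuous flow $\phi^t$ on $M$. Every compact orbit segment consists of finitely many straight segments and arcs of $\partial\Omega$. An orbit is reflected when it meets the boundary transversally. When it is tangent to the boundary, it glides along it as long as the boundary ahead is convex, and it continues in a straight line otherwise.
\end{thm}

The boundary has finitely many maximal convex arcs. Hence only finitely many orbits glide, and all other closed orbits are periodic trajectories. Reflections preserve the velocity component along the boundary. Near the boundary, this component therefore changes at a bounded rate along orbits.

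The reversal $\iota(x,v)=(x,-v)$ satisfies $\iota\phi^t=\phi^{-t}\iota$. Its fixed points are the \emph{normal states} $n(s)$, $s\in\partial\Omega$. An orbit that is normal at two different times is closed. We call it a \emph{brake orbit}, and it contains exactly two normal states.

The flow preserves the Liouville measure. Let $\lambda=\langle v,dx\rangle$. The states that cross a segment $c\subset \Omega$ in a given direction are oriented by $d\lambda$, which also gives them a measure $\mu$ of total mass $2|c|$. The maps that the flow induces between such transversals are smooth and symplectic outside a closed null set, so they preserve measure and orientation. The reversal preserves the measure and reverses the orientation.

\subsection{Spirals}
\begin{defi}
A \emph{spiral} about $z\in\C$ is an injective path $\sigma\colon(0,1)\to\C\setminus\{z\}$ with the following properties:
\begin{itemize}
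\item $\sigma(s)\to\infty$ as $s\to0$;
\item the tail $\sigma([\frac12,1))$ is relatively compact in $\C\setminus\{z\}$;
\item a continuous determination of $\arg(\sigma(s)-z)$ tends to $+\infty$ or to $-\infty$ as $s\to1$.
\end{itemize}
Accordingly, we call the spiral \emph{positive} or \emph{negative}.
\end{defi}

If $H$ is an orientation-preserving homeomorphism of $\C$, then $\arg(H(w)-H(z))-\arg(w-z)$ has a continuous real determination on $\C\setminus\{z\}$. Hence the definition makes sense in any oriented open disk. An orientation-reversing homeomorphism exchanges positive and negative spirals.

\begin{lem}\label{spirals}
A positive and a negative spiral about the same point have infinitely many points in common.
\end{lem}

\begin{proof}
Otherwise their initial parts are disjoint proper rays. By the Schoenflies theorem we may assume that $z=0$ and that both rays are radial near infinity. Lift the spirals to the plane with coordinates $(\arg,\log|\cdot|)$. Each lift comes down a vertical half-line and then stays in a horizontal strip, where it tends to the right or to the left, respectively.

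The lift of the positive spiral is a properly embedded line. It separates the high points to the right of its half-line from the points far to the left. For every large integer $k$, the lift of the negative spiral, translated by $2\pi k$, starts on the first side and ends on the second. So the two lines meet. Different $k$ give different pairs of parameters, and hence different points.
\end{proof}

\section{Necks}

In Sections 3 and 4 we assume that $\Omega$ has only finitely many double normals.

\subsection{Collars}
\begin{defi}
A side of a double normal $\nu$ is \emph{free} if $\partial\Omega$ does not touch the interior of $\nu$ from that side. A \emph{collar} on a free side is a one-sided neighbourhood of $\nu$ foliated by chords $\nu_y$, $0\le y\le y_0$, with $\nu_0=\nu$. We call $y$ the \emph{level}.

For $y>0$, consider the two angles between $\nu_y$ and $\partial\Omega$ on the side away from $\nu$. The collar is \emph{diverging} if they are always obtuse, and \emph{converging} if they are always acute. If there is a diverging collar, then $\nu$ is a \emph{neck} facing that side.
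\end{defi}

\begin{lem}\label{collar}
Every free side has a diverging or a converging collar. If $\nu$ is shortest among the nearby chords on that side, then it is a neck facing that side.
\end{lem}

\begin{proof}
Choose coordinates $(X,Y)$ with $\nu=\{0\}\times[0,\ell]$, the given side being $X>0$. Near the ends of $\nu$, the two walls are graphs over the $X$-axis. Let $h(s,s')$ be the distance between their points with abscissae $s$ and $s'$. Then $dh(0,0)=0$ and $h_{12}(0,0)=-1/\ell<0$. It suffices to find a smooth curve $(s(y),s'(y))$ from the origin, with both derivatives positive, along which $h_1$ and $h_2$ are both positive or both negative for $y>0$.

If the Hessian at the origin has a negative eigenvalue, then the smallest eigenvalue has an eigenvector with positive entries. Along its ray, $h_1,h_2<0$. Otherwise $h_{11}-h_{12}>0$ and $h_{22}-h_{12}>0$, so $\{h_1=h_2\}$ is a smooth curve of positive slope. The common value is non-zero for small $y>0$, because there are only finitely many double normals. Finally, $h$ decreases along the curve if the collar is converging, which proves the last claim.
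\end{proof}

From now on we use the collars of this proof and take $y_0$ small. A state in the collar is \emph{fast} if $|v_X|>\frac12$, and \emph{slow} otherwise. The velocity along the walls changes at a bounded rate, so a fast state crosses the whole collar monotonically in a short time. Slow states move from one wall to the other.

\begin{lem}\label{collardyn}
\leavevmode
\begin{enumerate}
\item During a stay in a diverging collar, the level first decreases strictly and then increases strictly. Either part may be empty, and there may be one flight along a leaf in between. An orbit that stays forever converges to $\nu$.
\item In a converging collar, an orbit that moves towards lower levels at some time goes on to reach $\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
In a diverging collar, the normal at a wall point is tilted from the leaf towards higher levels. A ray that arrives from a lower or equal level therefore leaves towards a strictly higher one. In a converging collar the roles of higher and lower are exchanged. This gives the monotonicity in both cases.

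Parametrize both walls by the level. Consider a reflection on the second wall at level $y$, between reflections on the first wall at levels $y_-$ and $y_+$. The law of reflection $h_2(y_-,y)+h_2(y_+,y)=0$ reads
\begin{equation}\label{EL}
\int_y^{y_-}|h_{12}(\eta,y)|\,d\eta+\int_y^{y_+}|h_{12}(\eta,y)|\,d\eta=2h_2(y,y),
\end{equation}
and there is a symmetric formula for the first wall. The right side is non-zero for $y>0$. Hence the levels of an orbit cannot converge to a positive limit, which completes (1).

Suppose that (2) fails. Then there are infinitely many consecutive reflections, at levels $y_1>y_2>\dots>0$. Put $d_i=y_i-y_{i+1}$, and let $m_i$ be the value of $|h_{12}|$ at the $i$-th flight. The right side of \eqref{EL} is negative, so
\[
m_{i+1}d_{i+1}\ge m_id_i\bigl(1-C(d_i+d_{i+1})\bigr)
\]
for a constant $C$. Since $\sum d_i<\infty$, the numbers $m_id_i$ are bounded away from zero. This contradicts $d_i\to0$.
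\end{proof}

\subsection{Cells}
We define \emph{cells} inductively. A cell is a compact flat surface whose boundary consists of arcs of $\partial\Omega$, the \emph{walls}, and of straight segments, the \emph{gates}. Walls and gates meet at right angles in the \emph{corners}.

The table $\Omega$ is a cell without gates. A \emph{double normal of a cell} $P$ is one that lies in $P$, ends on the walls and is disjoint from the gates. If we cut $P$ along such a double normal, then a resulting piece is again a cell provided that each of its new gates is a neck facing it.

In a cell, a straight segment is the unique shortest path between its endpoints.

\begin{lem}\label{cell}
There is a cell $P$, homeomorphic to a disk, none of whose double normals is a neck. If $\Omega$ has a neck or is not simply connected, then $P$ has a gate.
\end{lem}

\begin{proof}
Suppose that a cell has more than one boundary circle. Take a shortest path joining walls on two different circles. Its interior misses the walls, so it is a straight segment. It does not start in a corner. Indeed, it would either make an acute angle with the wall there, or run along the gate to a wall point of the same circle. It is therefore a double normal of the cell. By Lemma \ref{collar} it is a neck facing both sides, and cutting along it gives a new cell.

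If a simply connected cell has a double normal that is a neck, we cut along it and keep the piece that it faces. Each step uses a new double normal, so the process ends.
\end{proof}

We fix such a cell $P$. An orbit in $P$ is followed only until it reaches a gate, unless it runs along that gate.

\subsection{An embedded brake arc}
We use the two-dimensional case of a theorem of Irie.

\begin{thm}[Irie {\cite[Theorem 1.4]{Ir}}]\label{irie}
Let $Q$ be a compact connected oriented Riemannian surface with non-empty boundary, and let $r(Q)$ be its inradius. Then $Q$ contains a billiard path of length at most $4r(Q)$ that is perpendicular to $\partial Q$ at both ends and has at most one reflection in between.
\end{thm}

\begin{prop}\label{arc}
The cell $P$ contains a brake arc $\gamma$ that consists of at most two segments and is disjoint from the gates.
\end{prop}

\begin{proof}
If there are no gates, apply Theorem \ref{irie} to $P$. Otherwise choose disjoint diverging collars at the gates, and fix a small $\epsilon>0$.

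In each collar, discard the levels below some $y_1\in(0,\epsilon)$ and glue in a flat \emph{horn} along $\nu_{y_1}$. The horn is foliated by chords parallel to $\nu_{y_1}$. It continues the walls smoothly, narrows strictly from both sides, and closes up smoothly at a tip. We require that, over the first $L$ units of its length, the chords meet the boundary at angles $\pi/2+O(\epsilon)$. Extend the level to the horn so that it decreases towards the tip. The result is a flat disk $P'$ with smooth boundary. Its inradius is bounded independently of $L$, so we may assume that $L>4r(P')$.

Let $\gamma$ be given by Theorem \ref{irie} for $P'$, and suppose that it meets a horn. All leaves of this horn and its collar make obtuse angles with the boundary. As in Lemma \ref{collardyn}(1), the level cannot attain a maximum there along the back-and-forth motion. So $\gamma$ leaves the collar, and by the length bound it only enters the first $L$ units of the horn.

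Where the level is minimal, $\gamma$ is reflected or ends, and no ray of $\gamma$ points to a lower level. These rays are therefore within $O(\epsilon)$ of the normal. Since $\gamma$ has at most two segments, it stays at levels below $O(\epsilon)$. For small $\epsilon$ it cannot leave the collar, a contradiction.

Thus $\gamma$ misses the horns and lies in $P$. If its middle reflection is perpendicular, we keep only the first segment.
\end{proof}

The arc $\gamma$ is embedded. We call its segments \emph{legs}, and denote the corresponding closed orbit in $M$ by $\hat\gamma$. The legs may touch the walls tangentially. From now on we only use that $\gamma$ has the properties stated in Proposition \ref{arc}.

\section{The surface of section}

\subsection{Crossings}
Label the two sides of $\gamma$ by $+$ and $-$. Let $D^\pm$ be the set of states outside $\hat\gamma$ that have a representative $(x,v)$ with $x$ on a leg and $v$ pointing to the $\pm$ side of that leg. Then $D^-=\iota D^+$, and every state over $\gamma$ lies in $\hat\gamma\cup D^+\cup D^-$.

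\begin{lem}\label{cross}
The sets $D^\pm$ are open disks. For $w\in D^\pm$ and small $\epsilon>0$, every orbit that starts close enough to $w$ meets $D^\pm$ exactly once in the time interval $(-\epsilon,\epsilon)$.
\end{lem}

\begin{proof}
The vectors over one leg that point to a given side form a rectangle $[0,\ell]\times(0,\pi)$. The law of reflection folds the edge over an endpoint of $\gamma$ in half. If there are two legs, the edge over their common vertex contains one state of $\hat\gamma$. Removing it leaves two intervals. One of them is folded, and the other is glued to the corresponding interval of the second rectangle. In both cases we obtain an open disk.

The second claim is clear if $w$ lies over an interior point of $P$. Otherwise let $\xi$ be the velocity of $w$ along the wall. There are three cases.

(i) \emph{$w$ lies over an endpoint of $\gamma$.} Then $\xi\ne0$. The signed distance from the leg is strictly monotone along nearby orbits.

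(ii) \emph{$w$ lies over a point where a leg touches the wall.} Let $Y$ be the signed distance from the leg, with $Y\le0$ on the wall. Since $w\notin\hat\gamma$, nearby orbits have a single transversal reflection. The function $Y$ strictly decreases before it and strictly increases after it. So they cross the leg once towards the wall and then once away from it.

(iii) \emph{$w$ lies over the vertex.} Let $\pm c$ be the velocities of $\hat\gamma$ along the wall, so that $|\xi|\neq c$. If $|\xi|>c$, the signed distances from both legs are strictly monotone along nearby orbits. These orbits enter the sector between the legs once, and then leave it once. If $|\xi|<c$, nearby orbits have a single transversal reflection, at a point outside the open sector. They leave the sector once before it, and enter it once after it.
\end{proof}

A \emph{crossing} is a meeting of an orbit with the disjoint union $D=D^+\sqcup D^-$. In cases (ii) and (iii) the state $w$ lies in both disks. It then counts as two simultaneous crossings, in the order found in the proof. With this convention, crossings of $D^+$ and $D^-$ alternate and depend continuously on the orbit. Each disk has measure $2|\gamma|$.

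\begin{rem}\label{general}
The local analysis applies to each branch of any brake orbit. Along a gliding arc, including its ends, one argues as in case (ii), with $Y$ the signed distance from the $C^1$ curve traced by the orbit. In particular, a reflection on a gliding arc counts as two crossings.
\end{rem}

\subsection{Orbits that do not cross}

\begin{lem}\label{closure}
If an orbit segment in $P$ does not meet $\gamma$ for $t\ge0$, then its $\omega$-limit set contains no state over $\gamma$. The same holds in backward time.
\end{lem}

\begin{proof}
By Lemma \ref{cross}, the limit set does not meet $D$. Suppose that it contains $\hat\gamma$. Then the orbit follows $\hat\gamma$ closely for a whole period, within one component of $P\setminus\gamma$.

This is impossible if $\gamma$ has two legs, because the sector between them contains no wall points near the vertex. So $\gamma$ is a double normal, and the orbit lies on a free side of it. By Lemmas \ref{collar} and \ref{cell}, this side has a converging collar. The orbit moves towards lower levels of the collar at arbitrarily late times. By Lemma \ref{collardyn}(2) it reaches $\gamma$, a contradiction.
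\end{proof}

\begin{prop}\label{barrier}
A maximal orbit segment in $P$ that does not meet $\gamma$ runs along a gate.
\end{prop}

\begin{proof}
Let $K\subset P$ be the closure of the image of the segment, together with all gates that this closure meets. The set $K$ is compact and connected, and it is disjoint from $\gamma$ by Lemma \ref{closure}. Every point of $K$ outside the gates lies on a maximal orbit segment contained in $K$.

Let $Q$ be the component of $P\setminus\gamma$ that contains $K$. Its closure $\overline Q$ is a disk, bounded by a subarc $\gamma_Q$ of $\gamma$ and an arc $[s_0,s_1]$ of $\partial P$. The arc $\gamma_Q$ is straight or has one convex corner. The angle of $\overline Q$ at $s_i$ is at most $\pi/2$, with equality only if $s_i$ is an endpoint of $\gamma$. Let $[u,v]\subset(s_0,s_1)$ be the smallest arc that contains $K\cap\partial P$. Then $u\ne v$.

Let $\beta$ be a shortest path in $\overline Q$ from a wall point of $[s_0,u]$ to a wall point of $[v,s_1]$. We show in four steps that $\beta$ is a double normal.

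\emph{Step 1: $\beta$ is disjoint from $\gamma_Q$.} A shortest path cannot pass through a convex corner, and it cannot touch a straight part of the boundary without following it. So if $\beta$ meets $\gamma_Q$, it has an endpoint at $s_0$ or $s_1$, say at $s_0$. Sliding this endpoint along the wall cannot shorten $\beta$. Hence $s_0$ is an endpoint of $\gamma$, and $\beta$ starts along $\gamma$. It follows that $\beta=\gamma_Q$, and the same argument at $s_1$ shows that $\gamma_Q=\gamma$.

Then $\gamma$ is a double normal that is shortest among the nearby chords on the free side $Q$. This makes it a neck, contrary to Lemma \ref{cell}.

\emph{Step 2: $K$ is disjoint from the component $O$ of $\overline Q\setminus\beta$ that contains $\gamma_Q$.} A point of $K\cap O$ does not lie on $\partial P$. It is therefore an interior point of a straight segment in $K$ with both ends on $[u,v]$. This segment meets $\beta$ on both sides of the point. Straight segments are the unique shortest paths, so the point lies on $\beta$, which is absurd.

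\emph{Step 3: $\beta$ is straight.} Otherwise it bends along a strictly concave arc of a wall in $(u,v)$. An interior point $w$ of this arc separates $u$ from $v$ in $\overline Q\setminus O$. By Step 2 and connectedness, $w\in K$. But every orbit through $w$ enters $O$ immediately, which contradicts Step 2.

\emph{Step 4: $\beta$ is perpendicular to the walls.} Consider its endpoint $s\in(s_0,u]$; the other one is treated in the same way. If $s$ is a corner, then sliding it along the adjacent wall shows that $\beta$ is the gate at this corner. If $s$ is not a corner and $s\ne u$, we can slide in both directions, and $\beta$ is perpendicular.

If $s=u$ is not a corner, sliding towards $s_0$ shows that the angle of $O$ at $u$ is at least $\pi/2$. On the other hand, $K$ contains an orbit through $u$. Its two rays are symmetric about the normal, and neither enters $O$. So this angle is also at most $\pi/2$.

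By minimality, no wall touches the interior of $\beta$ from the side of $O$, and $\beta$ is shortest among the nearby chords on that side. Thus $\beta$ is a neck, and by Lemma \ref{cell} it must be a gate. Then $\overline Q\setminus O=\beta$, and Step 2 gives $K\subset\beta$.
\end{proof}

\subsection{The return map}
The \emph{excursion} of $w\in D$ is its forward orbit in $P$ up to the next crossing. If there is a next crossing, we denote it by $f(w)$. Otherwise the excursion reaches a gate or continues forever. In the latter case, its $\omega$-limit set is a gate orbit, by Lemma \ref{closure} and Proposition \ref{barrier}.

Number the gates by $i=1,\dots,r$, where $r\ge0$. Fix diverging collars at the gates that are disjoint from each other and from $\gamma$. Let $T_i\subset D$ be the set of states whose excursion reaches the $i$-th gate. Let $C_i\supset T_i$ be the set of states whose excursion reaches it or converges to it. Finally, let $B_i(y)$ be the set of states whose excursion reaches the leaf $\nu_y$ of the $i$-th collar.

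\begin{prop}\label{return}
For small $y>0$ the following holds.
\begin{enumerate}
\item The sets $B_i(y)$ are disjoint closed disks, $B_i(y')\subset\operatorname{int}B_i(y)$ for $y'<y$, and $C_i=\bigcap_yB_i(y)$.
\item The set $T_i$ is open, connected and non-empty, and $\mu(C_i\setminus T_i)=0$.
\item The map
\[
f\colon D\setminus\textstyle\bigcup_iC_i\longrightarrow D\setminus\bigcup_i\iota C_i
\]
is a homeomorphism that preserves measure and orientation and exchanges $D^+$ and $D^-$. It maps $B_i(y)\setminus C_i$ onto $\iota B_i(y)\setminus\iota C_i$, and hence neighbourhoods of infinity onto neighbourhoods of infinity.
\item The excursions that end in a given compact subset of $D$ stay away from $\hat\gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E_y$ be the set of states over $\nu_y$ that have a representative pointing weakly towards the gate. It is a closed rectangle in which part of each edge over a wall is folded, so it is a closed disk. Its boundary consists of the two flights along $\nu_y$ and of an arc of nearly normal states over each endpoint.

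By Lemma \ref{collardyn}(1), the backward orbit of a state in $E_y$ leaves the collar through the interior of $E_{y_0}$. The resulting compact subsets of $E_{y_0}$ decrease as $y\to0$. Their intersection consists of the states that reach the gate, or converge to it, within the collar. By Proposition \ref{barrier}, the backward orbit of each such state crosses $\gamma$ without meeting a gate first. By compactness, the same holds for a neighbourhood of the intersection, with a uniform bound on the time and a uniform distance from the gates.

For small $y$, the backward flow therefore defines a continuous surjection $E_y\to B_i(y)$. It collapses each of the two flights along $\nu_y$ to a point and is injective otherwise. Moreover, no excursion enters the levels below $y$ twice. This proves (1).

The set $T_i$ is the image of the open disk of states that leave $P$ through the gate. The states in $C_i\setminus T_i$ are not recurrent, so they form a null set. This proves (2).

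An orbit that starts in $B_i(y)\setminus C_i$ turns around in the collar and leaves through $\iota E_y$. Its next crossing thus lies in $\iota B_i(y)$. Together with Lemma \ref{cross} and $f^{-1}=\iota f\iota$, this gives (3).

The excursions that end in $\iota B_i(y)$ consist of a part in the collar and of parts that form compact families disjoint from $\hat\gamma$. The same is true, without the part in the collar, for those that end in a compact set disjoint from all $\iota C_i$. This gives (4).
\end{proof}

\begin{cor}\label{growth}
Suppose that $\Omega$ has finitely many double normals and no neck, and let $N(t)$ be the number of periodic trajectories with at most $t$ crossings per period. Then either the flow has exactly two closed orbits, or
\[
\liminf_{t\to\infty}\frac{\log N(t)}{\log t}\ge2 .
\]
\end{cor}

\begin{proof}
Here $P=\Omega$, and $f^2$ extends to an orientation-preserving homeomorphism of the sphere $D^+\cup\{\infty\}$. By \cite{OU}, the invariant measure is homeomorphic to a multiple of the standard area. Albach \cite[Theorem 2.1]{Al} proved that such a map has exactly two periodic points, or else the number of its periodic orbits of period at most $t$ satisfies the displayed inequality. Only finitely many of these orbits glide, and reversal identifies at most two of them.
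\end{proof}

\section{The wave front}

In Sections 5 and 6 we assume that $\Omega$ has only finitely many brake trajectories. Then there are finitely many brake orbits, and the previous sections apply.

Let $s$ be a wall point that is neither a corner nor an endpoint of $\gamma$. The orbit of $n(s)$ is symmetric in time. By Proposition \ref{barrier}, it therefore crosses $\gamma$ in both time directions. Let $\sigma_0(s)\in D$ be the first crossing after time $0$. If $s\in\gamma$, we take the second of the two crossings at time $0$. Put $\sigma_k=f^k\circ\sigma_0$ wherever this is defined. We record three properties.

\begin{itemize}
\item[(F1)] The map $\sigma_0$ is continuous, and $\sigma_{-1}=\iota\circ\sigma_0$. If $s$ tends to an endpoint of $\gamma$, then $\sigma_0(s)$ tends to infinity, by Proposition \ref{return}(4).
\item[(F2)] Each $\sigma_k$ is injective. Indeed, an orbit with two normal states and no crossing between them would never cross $\gamma$.
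\item[(F3)] If $\sigma_j(s)=\sigma_k(s')$ with $j\ne k$, then the orbit of $n(s)$ is normal at two different times, so it is a brake orbit.
\end{itemize}

\subsection{Twisting at a gate}
Fix a gate. Drop the index $i$, and write $B$ for the interior of $B(y)$, with $y$ small.

\begin{lem}\label{twist}
Let $z\in T$.
\begin{enumerate}
\item As $s$ tends to a corner of the gate, $\sigma_0(s)$ stays in $\iota B\setminus\iota C$, and its argument about $\iota z$ tends to $+\infty$.
\item On $B\setminus C$, the function $\arg(f(w)-\iota z)-\arg(w-z)$ has a continuous real determination that is bounded below.
\item Let $c\colon[0,1]\to D$ be a path with $c^{-1}(C)=\{1\}$. Then, for infinitely many $t$, the excursion of $c(t)$ has a normal reflection in the collar.
\end{enumerate}
\end{lem}

\begin{proof}
For a slow state in the collar, let $x\in[0,1]$ be its normalized position on its leaf. Define its \emph{phase} $\psi\in\R/2\pi\Z$ to be $\pi x$ if it moves in the direction of increasing $x$, and $-\pi x$ otherwise. The phase is continuous, and it increases by $\pi$ during each flight from wall to wall.

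Choose an arc $Z\subset E_y$ of fast states, one over each point of $\nu_y$, that joins the two states tangent to the walls. Since these states reach the gate, $Z$ corresponds to a subset of $T$. The same formula extends $\psi$ to the annulus $E_y\setminus Z$. It has degree one on $\partial E_y$, oriented by the direction of the two flights. This is the boundary orientation given by $d\lambda$, because $\lambda$ has integral $2|\nu_y|>0$ over the boundary.

For $w\in B$, let $\psi_{\rm in}(w)$ be the phase at which its excursion enters through $E_y$. If $z$ corresponds to a point of $Z$, then $\psi_{\rm in}(w)-\arg(w-z)$ has degree zero. By compactness, it has a bounded real determination on $B\setminus T$. Since $T$ is open and connected, the same is true for every $z\in T$.

The same reasoning applies to $\iota E_y$, where $\psi$ also has degree $+1$. So if $\psi_{\rm out}(w)$ is the phase at which the excursion ending at $w$ leaves through $\iota E_y$, then $\psi_{\rm out}(w)-\arg(w-\iota z)$ has a bounded real determination on $\iota B\setminus\iota T$.

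(1) The orbit of $n(s)$ starts with a fixed phase. The phase that it gains before it leaves through $\iota E_y$ is continuous in $s$. It tends to $+\infty$ as $n(s)$ approaches the gate orbit.

(2) The phase gained between $E_y$ and $\iota E_y$ is a non-negative continuous determination of $\psi_{\rm out}\circ f-\psi_{\rm in}$.

(3) Since $T$ is open, the excursion of $c(1)$ converges to the gate. For $t$ near $1$, lift $\psi_{\rm in}(c(t))$ continuously to $\R$. This numbers the reflections in the collar by their lifted phases $k\pi$, continuously in $t$.

Consider the velocity along the wall at these reflections. Once it does not point towards the gate, it points strictly away at all later reflections in the collar. Let $m(t)$ be the number of the first reflection at which it does not point towards the gate. For $t=1$ it always points towards the gate, so $m(t)\to\infty$ as $t\to1$. But $m$ is locally constant near every $t$ for which the reflection with number $m(t)$ is not normal.
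\end{proof}

\subsection{Cells with gates}

\begin{thm}\label{nogates}
The cell $P$ has no gates.
\end{thm}

\begin{proof}
Suppose that it has. Then there is an open wall arc $J$ from an endpoint $e$ of $\gamma$ to a corner $q$ that contains no other endpoint of $\gamma$. Say that $q$ belongs to the first gate. We parametrize $J$ by $(0,1)$, from $e$ to $q$.

\emph{Step 1: each $\sigma_k$ with $k\ge0$ is defined on all of $J$, avoids $\bigcup_iC_i$, and tends to infinity at $e$.} Suppose that $\sigma_k$ is defined on $J$ and tends to infinity at $e$, as is the case for $k=0$. If it met $\bigcup_iC_i$, there would be a first parameter at which it does. By Lemma \ref{twist}(3), infinitely many of the orbits of $n(s)$, $s\in J$, would then be normal a second time. This contradicts our assumption. So $\sigma_{k+1}$ is defined on $J$, and it tends to infinity at $e$ by Proposition \ref{return}(3).

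\emph{Step 2: recurrence.} Extend $f$ to $\bigcup_iT_i$ by $\iota$. Up to null sets, this gives a measure-preserving bijection of $D$. By Poincar\'e recurrence, some point $z_0\in\iota T_1$ returns to $\iota T_1$. The point just before its return lies in $T_1$. We thus obtain points $z_0,\dots,z_n$ with $z_n\in T_1$ such that, for each $k<n$, one of the following holds:
\[
z_k\notin\textstyle\bigcup_iC_i\ \text{ and }\ z_{k+1}=f(z_k),\qquad\text{or}\qquad z_k\in\bigcup_iT_i\ \text{ and }\ z_{k+1}=\iota z_k .
\]

\emph{Step 3: $\sigma_k|_J$ is a positive spiral about $z_k$, for $0\le k\le n$.} For $k=0$ this follows from (F1), (F2) and Lemma \ref{twist}(1). Assume that it holds for some $k<n$.

The tail of $\sigma_{k+1}$ is relatively compact by Proposition \ref{return}(3). The path $\sigma_{k+1}$ avoids $z_{k+1}$, and its tail avoids a neighbourhood of $z_{k+1}$. In the first case of Step 2 this holds because $f$ is a homeomorphism. In the second case it holds because the image of $f$ avoids the open sets $\iota T_i$.

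On the disk that contains $z_k$, with $z_k$ and the sets $C_i$ removed, consider the circle-valued function
\[
\chi(w)=\arg(f(w)-z_{k+1})-\arg(w-z_k).
\]
Choose $y$ so small that $z_k\notin B_i(y)$ and $z_{k+1}\notin\iota B_i(y)$ whenever $z_k\notin T_i$. By Proposition \ref{return}(1), the first homology of the domain of $\chi$ is generated by the circles $\partial B_i(y)$, together with a small circle about $z_k$ in the first case. Since $f$ preserves orientation, $\chi$ has degree zero on all of them. So it has a continuous real determination.

This determination is bounded below on each of the connected sets $\operatorname{int}B_i(y)\setminus C_i$. If $z_k\in T_i$, this is Lemma \ref{twist}(2). If not, the two arguments have bounded determinations on the disks $\iota B_i(y)$ and $B_i(y)$. Outside these sets, the tail of $\sigma_k$ lies in a compact subset of the domain of $\chi$. Hence $\chi$ is bounded below along the tail, and the argument of $\sigma_{k+1}$ about $z_{k+1}$ tends to $+\infty$.

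\emph{Step 4: conclusion.} By Lemma \ref{twist}(1), $\sigma_0|_J$ is also a positive spiral about $\iota z_n\in\iota T_1$. Since $\iota$ reverses orientation, $\sigma_{-1}|_J=\iota\circ\sigma_0|_J$ is a negative spiral about $z_n$. By Step 3 and Lemma \ref{spirals}, the paths $\sigma_n$ and $\sigma_{-1}$ have infinitely many common points. By (F3) there are infinitely many brake orbits, a contradiction.
\end{proof}

\subsection{The global return map}
We now know that $P=\Omega$ is a disk without necks, and that $f$ is a homeomorphism of $D$. Every orbit other than $\hat\gamma$ crosses both disks infinitely often.

Let $J$ be a component of the complement in $\partial\Omega$ of the finitely many endpoints of brake orbits. The arc $L_0=\sigma_0(J)$ lies in one of the two disks, which we call $D^*$. Write $a=2|\gamma|=\mu(D^*)$.

\begin{thm}\label{two}
The map $g=f^2$ has exactly one periodic point $x$ in $D^*$, and $x$ lies on a brake orbit. The arcs $L_n=g^n(L_0)$, $n\in\Z$, are pairwise disjoint and join $x$ to infinity. There are an irrational number $\alpha$ and a continuous map $\vartheta\colon D^*\setminus\{x\}\to\R/\Z$ with
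\[
\vartheta\circ g=\vartheta+\alpha,\qquad \vartheta(L_n)=n\alpha,
\]
and $\vartheta$ respects the cyclic order of the arcs $L_n$.
\end{thm}

\begin{proof}
Work on the sphere $D^*\cup\{\infty\}$. By (F2) and (F3), the $L_n$ are pairwise disjoint embedded open arcs. They have equal measure, so they are null sets. Each end of $L_0$ is $\infty$ or a point on a brake orbit. For the moment, replace $g$ by a power that fixes both ends.

Suppose that the two ends coincide. Then the closures of the $L_n$ are Jordan curves that meet only in this point. Let $U_0$ be a side of $L_0$ whose measure is at most that of the other side, and put $U_n=g^n(U_0)$. If $L_m$ lay in $U_n$ for some $m\ne n$, then one side of $L_m$ would have smaller measure than $U_n$, which is impossible. Hence the $U_n$ are pairwise disjoint. This is absurd, since they all have the same positive measure.

So the ends are distinct, and the arcs $L_n$ are cyclically ordered. Let $a\alpha$ be the measure of the sector swept counterclockwise from $L_0$ to $L_1$ around the first end. Since $g$ preserves orientation and measure, the sector from $L_m$ to $L_n$ has measure $(n-m)a\alpha$ modulo $a$. For $m\ne n$ this measure lies strictly between $0$ and $a$. Hence $\alpha$ is irrational, and the arcs are ordered like the points $n\alpha\in\R/\Z$.

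These points are dense. So the assignment $L_n\mapsto n\alpha$ extends, by means of the cyclic order, to a continuous map $\vartheta$ on the complement of the two ends. It satisfies $\vartheta\circ g=\vartheta+\alpha$. In particular, the two ends are the only periodic points.

One of the ends is therefore $\infty$, and the other one is the unique periodic point $x$ in $D^*$. Being unique, it is fixed by $f^2$, so there was no need to pass to a power.
\end{proof}

\section{The exceptional case}

By Theorem \ref{two}, the flow has exactly two closed orbits: $\hat\gamma$ and the brake orbit $\hat\gamma'$ through $x$. Let $\gamma'$ be the arc traced by the latter, and let $e'$ and $e''$ be its endpoints. We choose the notation so that $e'$ is an end of $J$.

\subsection{The second orbit is a polygon}

\begin{prop}\label{noglide}
The orbit $\hat\gamma'$ does not glide.
\end{prop}

\begin{proof}
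For $s\in J$ close to $e'$, the orbit of $n(s)$ follows $\gamma'$ and is then reflected near $e''$. Let $\tau(s)$ be the signed position of this reflection along the wall, measured from $e''$, and let $\xi(s)$ be the velocity along the wall. Since $s$ is not the endpoint of a brake orbit, $\xi(s)\ne0$. So $\xi$ has a constant sign.

Let $N(s)$ be the number of crossings, strictly before this reflection, with the branch of $\gamma'$ that the orbit is following. By Remark \ref{general}, crossings depend continuously on $s$. Thus $N$ can only change when $\tau(s)=0$. Near such a parameter there is exactly one crossing close to the reflection, and it precedes the reflection if and only if $\tau\xi>0$. Therefore $N-\mathbf 1_{\{\tau\xi>0\}}$ is locally constant, and $N$ is bounded as $s\to e'$.

Now suppose that $\gamma'$ contains a gliding arc. Along a compact interior subarc of it, the orbit of $n(s)$ consists of chords of a convex arc that contains no segment. These chords become arbitrarily short as $s\to e'$. Each reflection between them counts as two crossings, so $N(s)\to\infty$. This is a contradiction.
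\end{proof}

\subsection{Its rotation number}
Assume now that $\gamma'$ is nowhere tangent to the boundary, so that the flow is smooth near $\hat\gamma'$. The \emph{rotation number} $\theta$ of $\gamma'$ is half the average number of times per period that an infinitesimally close orbit crosses $\gamma'$. These crossings are the zeros of a transverse Jacobi field, together with one change of side at each oblique reflection. By Sturm theory, an elliptic orbit has Floquet multipliers $e^{\pm2\pi i\theta}$.

\begin{prop}\label{rotation}
The orbit $\hat\gamma'$ is elliptic, $\theta$ is irrational, and $\theta=|\gamma'|/|\gamma|$.
\end{prop}

\begin{proof}
Near $x$, use the chart on $D^*$ obtained by flowing to a small smooth transversal of $\hat\gamma'$. In this chart, $g$ is the smooth Poincar\'e map. The arc $L_0$ is smooth up to $x$, with a tangent ray $\zeta$. If $A=dg_x$, then $L_n$ is tangent to $A^n\zeta$.

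Suppose that some power $A^k$, $k\ge1$, fixes a ray. Then all the rays $A^{kn}\zeta$ lie in one closed half-plane. Near $x$, the arcs $L_{kn}$ are therefore linearly ordered, and $g^k$ preserves this order. So $L_0,L_k,L_{2k},\dots$ is a monotone sequence, which is impossible for the cyclic order of an irrational rotation.

Hence $A$ is conjugate to an irrational rotation, and the first two claims follow. Blow up $x$ to the circle $S$ of rays. The rays $A^n\zeta$ are distinct and dense in $S$, so $\vartheta$ extends continuously to $S$.

Next we construct a second angle function. Choose a smooth non-increasing function $\rho$ with $\rho=1$ on $(-\infty,-1]$ and $\rho=0$ on $[1,\infty)$. For $w\in M\setminus\hat\gamma'$, let $t_j$ be the times at which its orbit crosses $\gamma'$ from left to right, counted with multiplicity. Put
\[
\Theta(w)=\sum_j\rho(t_j)\in\R/\Z ,
\]
where only the finitely many terms with $|t_j|<1$ matter. This function is continuous by Remark \ref{general}. It extends continuously to $S$, where it counts the crossings of the linearized flow.

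Along the flow, $\Theta$ has the derivative $\dot\Theta=-\sum_j\rho'(t_j)\ge0$. Let $F(w)$ be the integral of $\dot\Theta$ along the orbit from $w\in D^*$ to $g(w)$. The states that cross $\gamma'$ from left to right have total measure $2|\gamma'|$. Computing the Liouville integral of $\dot\Theta$ from the two transversals gives
\begin{equation}\label{flux}
\int_{D^*}F\,d\mu=\int_M\dot\Theta=2|\gamma'| .
\end{equation}

On the annulus $S\cup(D^*\setminus\{x\})$, the map $\vartheta$ has degree $\pm1$. So $\Theta=d\vartheta+u$ for an integer $d$ and a continuous real function $u$. Since $F$ is a real determination of $\Theta\circ g-\Theta$, there is a constant $c$ with
\[
F=c+u\circ g-u .
\]
Averaging along an orbit in the compact circle $S$ gives $c=\theta$. On $D^*$, the coboundary $u\circ g-u$ is integrable by \eqref{flux}. Its integral vanishes, by the ergodic theorem and Poincar\'e recurrence. Thus \eqref{flux} becomes $2|\gamma|\,\theta=2|\gamma'|$.
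\end{proof}

\section{Main theorem}

We now collect the results.

\begin{proof}[Proof of Theorem \ref{mainint}]
Suppose that $\Omega$ has only finitely many brake trajectories. By Theorem \ref{nogates} and Lemma \ref{cell}, it is simply connected and has no neck. By Theorem \ref{two}, the flow has exactly two closed orbits, and both are brake orbits. The first is a polygon by construction, and the second is a polygon by Proposition \ref{noglide}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
An arc with at most two segments exists by Proposition \ref{arc}, and Sections 4 to 6 apply to any such arc $\gamma$. Since $x$ is fixed by $f^2$, the orbit $\hat\gamma'$ has exactly two crossings per period. They are exchanged by $\iota$, so they lie over the same point. The remaining claim is Proposition \ref{rotation}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{classes}]
Suppose that there are only finitely many brake trajectories, so that $\Omega$ is exceptional. We have seen that it is simply connected and has no neck. By Lemma \ref{collar}, this excludes (1) and (2).

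In case (3), the two double normals are $\gamma$ and $\gamma'$. A Jacobi field along a double normal has at most one zero per flight, so $\theta\le1$. Since $\theta$ is irrational, Theorem \ref{rigid} gives $|\gamma'|<|\gamma|$. Exchanging the two arcs gives the opposite inequality.

In case (4), the vertices of each of the two trajectories form an isolated real solution of a semialgebraic system with algebraic coefficients. So they are algebraic. Hence $\theta=|\gamma'|/|\gamma|$ is algebraic. The linearized Poincar\'e map of $\gamma'$ is determined by the lengths, reflection angles and boundary curvatures along $\gamma'$, and its eigenvalue $e^{2\pi i\theta}$ is algebraic as well. But $\theta$ is irrational, so $e^{2\pi i\theta}=(-1)^{2\theta}$ is transcendental by the Gelfond--Schneider theorem \cite{Bk}. This is a contradiction.
\end{proof}

\end{document}
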